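# Galois representations for torsion classes on hyperbolic 3-manifolds of simplest type

Claude

*Autonomous unpublished manuscript*

**Abstract.** We attach Galois representations to the mod $p$ cohomology of the compact arithmetic hyperbolic 3-manifolds defined by quadratic forms over totally real fields $k\ne\mathbf Q$. The trace fields of these manifolds are neither totally real nor CM. The representation we construct is the Asai form of the one conjectured by Calegari and Venkatesh. The main step is a nonvanishing theorem for a theta lift of torsion classes to $\mathrm{Sp}_6$.

## 1. Introduction

Let $F$ be a number field with exactly one complex place, and $D$ a quaternion algebra over $F$ ramified at all real places. Congruence subgroups of $D^\times/F^\times$ are lattices in $\mathrm{PGL}_2(\mathbf C)$, and their homology can contain a great deal of torsion [BV]. Calegari and Venkatesh [CV, §2.2] conjectured that Hecke eigenclasses in this torsion have Galois representations attached to them. They offered their numerical Jacquet–Langlands theorem as evidence.

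For $F$ imaginary quadratic and $D$ split, Scholze [Sc] constructed the representations by finding the manifold in the boundary of a Shimura variety. Once $[F:\mathbf Q]>2$, the field $F$ lies in no CM field and that method does not apply. We know of no earlier construction over such fields. Here we treat the manifolds that contain a totally geodesic surface.

### 1.1. The theorems

Let $k\ne\mathbf Q$ be totally real, with ring of integers $O$. Let $V$ be a quadratic space of dimension 4 over $k$, of signature $(3,1)$ at one real place $\sigma_0$ and positive definite at the others. Put $G=\mathrm{SO}(V)$ and $F=k(\sqrt{\det V})$, and let $\chi$ be the character of $F/k$. The space $\mathcal H$ of negative lines at $\sigma_0$ is hyperbolic 3-space. For $K\subset G(\mathbf A_f)$ open compact, put
$$Y(K)=G(k)\backslash(\mathcal H\times G(\mathbf A_f)/K).$$

Fix an integral lattice $L\subset V$ and an odd prime $p$, unramified in $k$, at which $L$ is self-dual. Put $\kappa=\overline{\mathbf F}_p$. Let $S$ be a finite set of rational primes containing $2$ and $p$. We require that each $\ell\notin S$ is unramified in $k$, that $L_\ell$ is self-dual, and that $K=K^\ell\times\mathrm{SO}(L_\ell)$. The level at $p$ is arbitrary.

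For a place $v$ not above $S$ (we write $v\notin S$), let $\mathbf T_v$ be the algebra of spherical Hecke operators that are invariant under $\mathrm O(L_v)$. An eigenclass for these algebras has at each $v\notin S$ a Hecke polynomial $P_v(X)$ of degree four. Its roots are the eigenvalues of the Satake parameter in the standard representation. We call the class *Eisenstein* if, for some Hecke character $\psi$ with $\psi^2=1$ and almost all $v$, the roots are $\psi(v)\cdot(q_v,1,q_v^{-1},\chi(v))$. These are the eigenvalues that occur in $H^0$.

**Theorem A.** (Proved in §6.) *Let $\varphi\in H^1(Y(K),\kappa)$ be an eigenclass that is not Eisenstein. There is a continuous semisimple representation*
$$r:\mathrm{Gal}(\bar k/k)\longrightarrow \mathrm O_4(\kappa),$$
*unramified outside $S$, such that $\det(X-r(\mathrm{Frob}_v))=P_v(X)$ for every $v\notin S$.*

In the language of [CV] this reads as follows. Write $\iota(g)=\mathrm{tr}(g)^2/\det(g)$ for $g\in\mathrm{PGL}_2$.

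**Theorem B.** (Proved in §6.) *Let $F$ have one complex place and be quadratic over a totally real field $k\neq\mathbf Q$. Let $D=B\otimes_kF$, with $B$ a quaternion algebra over $k$, be ramified at all real places. Let $p$ be odd and unramified in $F$, with $D$ split above $p$. Let $(a_u)$ be a system of Hecke eigenvalues in $H^1(-,\kappa)$ of a congruence manifold for $D^\times/F^\times$, of any level.*

*Then there are representations $r:\mathrm{Gal}(\bar k/k)\to\mathrm O_4(\kappa)$ and $\rho:\mathrm{Gal}(\bar k/F)\to\mathrm{PGL}_2(\kappa)$ such that, for almost all $v$:*

1. *If $v$ is inert, with $u$ above it, then $\mathrm{tr}\,r(\mathrm{Frob}_v)=a_u/q_v$ and $\iota(\rho(\mathrm{Frob}_u))=a_u^2/q_u$.*
2. *If $v=uu'$ splits, then $\mathrm{tr}\,r(\mathrm{Frob}_v)=a_ua_{u'}/q_v$ and*
$$\{\iota(\rho(\mathrm{Frob}_u)),\ \iota(\rho(\mathrm{Frob}_{u'}))\}=\{a_u^2/q_v,\ a_{u'}^2/q_v\}.$$

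The algebras $D$ of this shape are those whose manifolds contain totally geodesic surfaces [MR]. Since the level at $p$ is arbitrary, classes with twisted coefficients are covered too.

**Remark.** This falls short of the full conjecture of [CV] in two ways. First, we work modulo $p$ and say nothing about deformation rings. Second, we obtain the Asai representation and not a $\mathrm{GL}_2$-valued one. At a split place we therefore do not determine which of $u,u'$ is which. This is the usual ambiguity by the outer automorphism of an even orthogonal group.

Both theorems come from a case of functoriality for torsion. The Hilbert–Siegel variety $\mathrm{Sh}_J$ and the bundle $\mathcal V$ in it are defined in §§2–3.

**Theorem C.** (Proved in §5.) *Let $\varphi$ be as in Theorem A and let $\ell\notin S$. Let $\psi$ be a quadratic Hecke character, nontrivial at $\sigma_0$ and unramified above $\ell$. For some level $J$ of $\mathrm{Sp}_6$ that is hyperspecial at $\ell$, there is an eigenclass in $H^0(\mathrm{Sh}_J,\mathcal V)\oplus H^1(\mathrm{Sh}_J,\mathcal V)$ whose Hecke polynomial has roots*
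$$\chi(v)\cdot\big(\psi(v)\cdot\text{roots of }P_v,\ q_v,\ 1,\ q_v^{-1}\big)$$
*at every $v\mid \ell$ and at almost every other $v$.*

### 1.2. The method, and earlier work

Harris, Soudry and Taylor [HST, Ta] constructed Galois representations for Bianchi cusp forms by theta lifting to genus two. For a torsion class, the Fourier coefficients of that lift would be sums of geodesic periods over class groups. We see no way to show that these are nonzero modulo $p$.

We go one step further up Rallis's tower, to genus three. There the special cycles are points, and a class in $H^1(Y(K))$ lifts to coherent $H^1$. If the lifted eigensystem did not occur, the lift would have an equivariant trivialization. Expanding that trivialization along a closed geodesic produces a dihedral Hilbert modular form with the wrong global sign, in the sense of [LL]. No such form exists. We deduce that point reflections act on $\varphi$ by $-1$, and this forces $\varphi$ to be Eisenstein.

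The theta classes are those of Kudla and Millson [KM]; Berger [Be] studied their integrality. The idea of obtaining them algebraically, with torsion coefficients, from the higher cohomology of non-ample line bundles is due to Kallal and Venkatesh [KV]. Their Fourier expansions are treated by Kallal [Ka]. We need a version over totally real fields and relative to the cusps, so we give the construction. The twisting argument of §6 is in the spirit of [Ta] and [Sc].

### 1.3. An example

Take $k=\mathbf Q(\sqrt5)$ and the form $x_1^2+x_2^2+x_3^2-\frac{1+\sqrt5}2x_4^2$. Then $F$ is the quartic field of discriminant $-400$. The manifolds are commensurable with the reflection orbifold of the right-angled dodecahedron. Theorem A applies to all of them, for every $p\ne2,5$.

### 1.4. A guide

Section 2 records the results we quote. Section 3 constructs the theta class, and §4 uses it to lift torsion classes. Section 5 is the heart of the paper and proves Theorem C. Section 6 deduces Theorems A and B.

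## 2. Notation and background

Write $\mathbf A^p$ for the finite adeles of $k$ away from $p$, and $O_{(p)}=O\otimes\mathbf Z_{(p)}$. For $x\in V^n$ let $T(x)=((x_i,x_j))$ be the Gram matrix. Let $C\supset\kappa$ be a complete algebraically closed field with a nontrivial absolute value.

Put $H=\mathrm{Sp}_{2n}$ over $k$. For neat $J\subset H(\mathbf A^p)$, let $\mathrm{Sh}_J=\mathrm{Sh}^{(n)}_J$ be the moduli space over $C$ of abelian schemes of dimension $n[k:\mathbf Q]$ with $O$-action, prime-to-$p$ polarization and symplectic level $J$ structure, up to prime-to-$p$ isogeny.

This is an irreducible component of a smooth PEL variety, and it has a smooth model over the Witt vectors of $\kappa$. Its global functions are constant, by Koecher's principle. We write $\mathrm{Sh}$ for the limit over $J$, and $\omega$ for the determinant of the Hodge bundle.

**Proposition 2.1.** *Let $n=3$, and let $\mathcal V$ be an $H(\mathbf A^p)$-equivariant bundle, defined over $\kappa$ and filtered by automorphic bundles. Then $H^0(\mathrm{Sh}_J,\mathcal V)$ and $H^1(\mathrm{Sh}_J,\mathcal V)$ are finite-dimensional.*

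*Let $\Sigma$ be a finite set of primes containing $p$, the primes ramified in $k$, and those where $J$ is not hyperspecial. To each system of Hecke eigenvalues outside $\Sigma$ in these groups is attached a semisimple representation $\mathrm{Gal}(\bar k/k)\to\mathrm O_7(\kappa)$, unramified outside $\Sigma$. Its Frobenius polynomials are the standard Hecke polynomials.*

*Proof.* We may assume $\mathcal V$ is automorphic. The boundary of the minimal compactification has codimension $c=3[k:\mathbf Q]$. By Lan [La], for $i<c-1$ the group $H^i$ agrees with the cohomology of the canonical extension on a toroidal compactification.

Serre duality replaces this by a subcanonical extension. By induction on highest weights, allowing all degrees, we may take the bundle to come from a representation that lifts to characteristic zero. By Boxer's main theorem [Bo] (see also [GK]), its cohomology modulo $p$ is then a Hecke subquotient of a lattice of characteristic zero cusp forms, with the weight twisted by an arbitrarily large power of $\omega$.

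Those forms generate discrete series at infinity. Arthur's transfer [Ar] and [BLGGT, Theorem 2.1.1] attach seven-dimensional representations to them, which are orthogonal by [BC]. Reduce modulo $p$. ∎

This is our only use of [Ar]. The results on which [Ar] was conditional are treated in [AGIKMS] and [HD].

**Proposition 2.2** (Howe [Ho], Rallis [Ra]). *Let $v\notin S$. There is a homomorphism $\tau\mapsto\tau'$ from the spherical Hecke algebra of $\mathrm{Sp}_6(k_v)$ to $\mathbf T_v$ such that $\tau1_{L_v^3}=\tau'1_{L_v^3}$ in the Weil representation. On Satake parameters it is*
$$g\mapsto\chi(v)\big(g\oplus\mathrm{diag}(q_v,1,q_v^{-1})\big).$$

Both Satake isomorphisms are defined over $\mathbf Z[1/q_v]$, so this holds over $\kappa$.

## 3. The theta class

In this section $1\le n\le 3$, and $W\subset V$ is a subspace of dimension $2$ or $4$ such that $L_W=L\cap W$ is self-dual at $p$. Put $d=0$ if $W$ is totally definite, and $d=n$ otherwise. In the second case $\mathcal H_W$ is the space of negative lines of $W$ at $\sigma_0$.

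Fix $m\ge1$. Let $\mathcal G=\mathcal G_W$ be the group of elements of $\mathrm{SO}(W)(k)$ that preserve $L_W\otimes\mathbf Z_p$ and act trivially on $L_W/p^m$. Let $\varepsilon:\mathcal G\to\{\pm1\}$ record whether the two halves of the negative cone are exchanged. Let $\Omega=\Omega_W$ be the space of $\kappa$-valued Schwartz functions on $(W\otimes\mathbf A^p)^n$, with the Weil representation of $\mathrm{SO}(W)(\mathbf A^p)\times H(\mathbf A^p)$.

Let $A$ be the universal abelian scheme, and put $\pi:\mathbf A=A\otimes_OL_W\to\mathrm{Sh}$. The polarization and the form on $W$ give a symmetric map $\phi:\mathbf A\to\mathbf A^\vee$. Let $\mathcal L$ be the pullback of the Poincaré bundle by $(1,\phi)$.

We always pass to the tower of prime-to-$p$ isogenies onto $\mathbf A$, on which $\mathcal G\times H(\mathbf A^p)$ acts. Cohomology of $\mathcal L$ means the direct limit over this tower.

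### 3.1. The cusp

Let $\mathfrak T$ be the pro-analytic space of characters $T\mapsto q^T$ of $\mathrm{Sym}_n(O_{(p)})$ for which $|q^T|=\exp(-\sum_\sigma\mathrm{tr}\,T_\sigma Y_\sigma)$ with all $Y_\sigma$ positive definite. Let $R$ be its ring of functions.

Mumford's construction [FC] gives a map $\mathfrak T\to\mathrm{Sh}$, whose translates by $H(\mathbf A^p)$ we call the cusps. The map is equivariant for
$$P=\mathrm{Sym}_n(\mathbf A^p)\rtimes\mathrm{SL}_n(O_{(p)})\subset H(\mathbf A^p).$$
The two factors act by $q^T\mapsto\mathbf e(\mathrm{tr}\,bT)q^T$ and $q^T\mapsto q^{a^tTa}$, where $\mathbf e$ is the additive character used to define $\Omega$.

Put $\mathbf L=(L_W\otimes\mathbf Z_{(p)})^n$. Over $\mathfrak T$ the tower consists of quotients $\mathcal T_\Lambda/\Lambda$. Here $\Lambda\subset L_W^n$ is a small lattice of index prime to $p$, and $\mathcal T_\Lambda$ is the torus whose character group is the dual lattice $\Lambda^*\subset\mathbf L$. Sections of $\mathcal L$ over $\mathcal T_\Lambda$ are series
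$$\sum_xc(x)\,q^{T(x)}\zeta^x,\tag{1}$$
and $\Lambda$ acts on them by translating $c$.

For $\beta>0$ and a compact convex subset $\mathcal D$ of one half of the negative cone at $\sigma_0$, put
$$Z(\mathcal D,\beta)=\{x\in(W\otimes\mathbf R)^n:\ \|((x_i,z)_{\sigma_0})_i\|\le\beta\text{ for some }z\in\mathcal D\}.$$
If $W$ is totally definite, let $Z$ be the whole space.

Let $\mathcal S$ be the space of functions $c:\mathbf L\to\kappa$ supported in some lattice and in some $Z$. On $Z$ the quantity $\sum_\sigma\mathrm{tr}\,T(x)_\sigma Y_\sigma$ grows like $|x|^2$. So for $c\in\mathcal S$ the series (1) converges, and only finitely many $x$ contribute to each $T$.

**Lemma 3.1.** *(a) The group $\varinjlim_\Lambda H^j(\Lambda,\mathcal S)$ is $\Omega\otimes\varepsilon^n$ for $j=d$, and is zero otherwise.*

*(b) Let $d=n$, and consider the resulting morphism $\Omega\otimes\varepsilon^n[-n]\to R\Gamma(\Lambda,\mathcal S)\to\mathcal S$ of $\mathcal G$-modules. Suppose $T(x)$ is invertible. Then the component at $x$ of the class attached to $\Phi$ is $\Phi(x)$ times the Poincaré dual of $\{z\in\mathcal H_W:z\perp x\}$. This set is empty unless $T(x)$ is totally positive.*

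*Proof.* For functions on a single coset of $\Lambda$, the cochains of $\Lambda$ are the cellular cochains of $(W\otimes\mathbf R)^n$ supported in some $Z$. This settles the definite case.

In the other case, $x\notin Z(\mathcal D,\beta)$ exactly when some unit vector $\eta\in\mathbf R^n$ satisfies $\sum\eta_i(x_i,z)>\beta$ for all $z\in\mathcal D$. For fixed $\eta$ the set of such $x$ is convex and nonempty. For fixed $x\notin Z$ the set of such $\eta$ is contractible.

So the complement of $Z$ has the homotopy type of $S^{n-1}$. The cohomology with supports is therefore one-dimensional and lies in degree $n$. It is generated by the pullback of the generator of $H^n(\mathbf R^n,\mathbf R^n-0)$ under $x\mapsto((x_i,z))_i$. Summing over cosets gives (a).

Letting $z$ vary gives the equivariant class on $\mathcal H_W\times(W\otimes\mathbf R)^n$. Restricting it to $\mathcal H_W\times\{x\}$ gives (b). ∎

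We call the classes in (a) *Thom classes*.

### 3.2. The cohomology of $\mathcal L$

**Lemma 3.2.** *We have $R^j\pi_*\mathcal L=0$ for $j\ne d$, and*
$$R^d\pi_*\mathcal L=\Omega\otimes\varepsilon^n\otimes\mathcal M^{-1},$$
*where $\mathcal M=\mathcal M_W$ is equivariantly isomorphic to $\omega^{\dim W/2}$. At the cusp, the Thom classes trivialize $\mathcal M$. Up to a constant this is the usual trivialization.*

*Proof.* The bundle $\mathcal L$ is nondegenerate and separable. By Mumford [Mu] it has cohomology in a single degree, and this cohomology is an irreducible representation of the theta group. By the Stone–von Neumann theorem, the limit over the tower is $\Omega$ tensored with a line bundle.

Over $\mathfrak T$, the Thom classes give a map of Heisenberg modules from $\Omega$ to $R^d\pi_*\mathcal L$. We check that it vanishes at no point.

Split $(W\otimes\mathbf R)^n$ orthogonally into a positive and a negative subspace. The Thom class can be supported near the first. Functions $c'$ supported near the second define sections $\sum c'(x)q^{-T(x)}\zeta^{-x}$ of $\mathcal L^{-1}$, and they have a Thom class in the complementary degree. The constant term of the product of two such sections is $\sum c(x)c'(x)$. So the cup product of the two classes, taken on the same coset, maps to the intersection number $\pm1$ in the top cohomology of $\Lambda$.

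This determines the degree and trivializes the line bundle at the cusp. The trivialization is $P$-equivariant, by the formulas for the Schrödinger model. The group $\mathcal G$ acts on the line bundle by constants, and Lemma 3.1 shows that these are $\varepsilon^n$.

It remains to identify $\mathcal M$. By restricting to a product with a fixed abelian variety we may assume $n=3$. Everything is defined over the Witt vectors.

Let $g$ be the relative dimension of $\mathbf A$. Comparing $\mathcal L$ with $[2]^*\mathcal L$ shows that $\pi_*(c_1(\mathcal L)^{g+1})=0$ rationally. Grothendieck–Riemann–Roch then shows that $\mathcal M\otimes\omega^{-\dim W/2}$ is torsion at finite level.

On the complex fibre this bundle corresponds to a finite order character of an arithmetic subgroup of $\mathrm{Sp}_6(k)$. The character is congruence [BMS], and it has level prime to $p$ because $\mathrm{Sp}_6(O\otimes\mathbf Z_p)$ is perfect. So the bundle becomes trivial on the generic fibre in our tower. It is then trivial on the integral model, because the special fibre is irreducible.

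The trivialization is unique up to a scalar and $H(\mathbf A^p)$ is perfect, so it is equivariant. Finally, the ratio of the two trivializations at the cusp is invariant under $\mathrm{Sym}_n(\mathbf A^p)$, and so is constant. ∎

### 3.3. The class, relative to the cusps

Let $\mathbf A[\mathrm{Fr}^m]$ be the kernel of the $m$-th power of Frobenius, and put
$$\mathcal V=\mathcal V_W=\mathcal M\otimes\pi_*(\mathcal L|_{\mathbf A[\mathrm{Fr}^m]}).$$
The powers of the augmentation ideal filter $\mathcal V$ by automorphic bundles.

Over the ordinary locus this kernel is multiplicative, and the Poincaré biextension is canonically trivial on it. So on the Igusa tower, and in particular at the cusps, $\mathcal V=\mathcal M\otimes\kappa[\mathbf L/p^m]$. It follows that $\mathcal G$ acts trivially on $\mathcal V$.

For a module $M$, let $\mathrm{Ind}\,M$ denote the functions $H(\mathbf A^p)\to M$ that are right invariant under some open subgroup. Put $\mathcal Q=\mathrm{Ind}(R\otimes\kappa[\mathbf L/p^m])$. Expansion at all the cusps gives a diagram
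$$\begin{array}{ccccc}
R\Gamma(\mathbf A,\mathcal L\otimes\mathcal M)&\to&\mathrm{Ind}\,R\Gamma(\Lambda,\mathcal O(\mathfrak T\times\mathcal T_\Lambda))&\leftarrow&\mathrm{Ind}\,R\Gamma(\Lambda,\mathcal S)\\
\downarrow&&\downarrow&&\downarrow\\
R\Gamma(\mathrm{Sh},\mathcal V)&\to&\mathcal Q&\leftarrow&\mathrm{Ind}\,\mathcal S.
\end{array}$$
The vertical maps restrict to $\mathbf A[\mathrm{Fr}^m]$ and forget $\Lambda$. The lower right map is $c\mapsto\sum c(x)q^{T(x)}[\bar x]$, where $\bar x=x\bmod p^m$.

Using Godement resolutions and standard cochains, this is a commutative diagram of complexes of $\mathcal G\times P\times H(\mathbf A^p)$-modules, smooth for the last factor. We suppress the resolutions. Let $\mathcal E$ be the homotopy fibre product of the lower row.

The three upper terms have no cohomology below degree $d$. For the middle one, use relative GAGA and Kiehl's theorem on $\mathfrak T$. By Lemma 3.2, the group $H^d$ of their fibre product contains $\Omega\otimes\varepsilon^n$, embedded by $\Phi\mapsto(\Phi,\,h\mapsto h\Phi)$.

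A morphism from a module placed in degree $d$ to such a complex is determined by its effect on $H^d$. We therefore obtain a canonical morphism
$$\theta:\ \Omega\otimes\varepsilon^n[-d]\longrightarrow\mathcal E$$
in the equivariant derived category.

If $W$ is totally definite, further restriction to the zero section gives the usual theta series $\theta_W(\Phi)\in H^0(\mathrm{Sh},\mathcal M)$.

## 4. Lifting torsion classes

### 4.1. Framed classes

Suppose that $W$ is indefinite and $n=\dim W-1$. Let $K\subset\mathrm{SO}(W)(\mathbf A^p)$ be neat. Then
$$Y_W=\mathcal G\backslash(\mathcal H_W\times\mathrm{SO}(W)(\mathbf A^p)/K)$$
is a closed oriented $n$-manifold. Put $I=\kappa[\mathrm{SO}(W)(\mathbf A^p)/K]$, with dual $I^*$.

A *frame* is an $x\in\mathbf L$ such that $\det T(x)$ is a unit at $p$. The group $\mathcal G$ acts freely on the set $\mathcal X$ of frames. Let $\mathcal Q^+$ be the summand of $\mathcal Q$ on which the index $\bar x$ comes from a frame. Put
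$$\mathcal K=\mathrm{Cone}(R\Gamma(\mathrm{Sh},\mathcal V)\to\mathcal Q^+)[-1].$$
For each level $J$ there is an exact sequence
$$H^0(\mathrm{Sh}_J,\mathcal V)\to(\mathcal Q^+)^J\xrightarrow{\ \partial\ }H^1(J,\mathcal K)\to H^1(\mathrm{Sh}_J,\mathcal V).\tag{2}$$

A *framed class* is an element of $H^1(\mathcal G,\mathcal C\otimes\varepsilon)$, where $\mathcal C=[I^*\to\mathrm{Fun}(\mathcal X,I^*)]$ sits in degrees $0$ and $1$. Concretely, it is a function $f(x,g)$, taken modulo functions of $g$, such that
$$f(\gamma x,\gamma g)-\varepsilon(\gamma)f(x,g)$$
is independent of $x$ for each $\gamma\in\mathcal G$. We call $f$ *invariant* if this difference is zero.

Framed classes surject onto $H^1(Y_W,\varepsilon)$. The kernel consists of the classes of invariant functions.

Write elements of $\mathcal E$ as triples $(b,c,e)$ in $R\Gamma(\mathrm{Sh},\mathcal V)\oplus\mathrm{Ind}\,\mathcal S\oplus\mathcal Q[-1]$, and let $e^+$ be the projection of $e$ to $\mathcal Q^+$. With the usual signs, the formulas
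$$(b,c,e)\otimes g\otimes u\mapsto u(g)\,(b,e^+),$$
$$(b,c,e)\otimes g\otimes f\mapsto\Big(0,\sum_{x\in\mathcal X}c(x)f(x,g)q^{T(x)}[\bar x]\Big)$$
define a $\mathcal G$-invariant chain map $\mathcal E\otimes I\otimes\mathcal C\to\mathcal K$.

Let $\Phi\in\Omega$ be fixed by $K\times J$. It gives a map $I\to\Omega$, $g\mapsto g\Phi$. Pulling back $\theta$ and applying Poincaré duality on $Y_W$, we get a class in $H_0(\mathcal G,I\otimes R\Gamma(J,\mathcal E)\otimes\varepsilon)$. Its cap product with a framed class $f$ is the *lift*
$$\xi(f,\Phi)\in H^1(J,\mathcal K).$$

**Lemma 4.1.** *(a) The lift is equivariant in $\Phi$ for $H(\mathbf A^p)$, for its Hecke operators and for change of $J$. Hecke operators of $\mathrm{SO}(W)$ act adjointly on $f$ and $\Phi$.*

*(b) If $f$ is invariant, then $\xi(f,\Phi)=\partial\Theta(f,\Phi)$, where*
$$\Theta(f,\Phi)(h)=\sum_{(x,g)\bmod\mathcal G}\mathrm{sgn}(x)\,f(x,g)\,(h\Phi)(g^{-1}x)\,q^{T(x)}[\bar x].$$
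*Here $x$ runs over totally positive frames, and $\mathrm{sgn}(x)=\pm1$ is the index of the zero of $z\mapsto((x_i,z))_i$.*

*(c) If $f$ is $\mathrm{SL}_n(O_{(p)})$-invariant on totally positive frames, then $\xi(f,\Phi)$ is $P$-invariant.*

*Proof.* Part (a) holds because $\theta$ is a morphism of representations, and Hecke operators are endomorphisms of the permutation modules by which we pull it back.

For invariant $f$, the lift is $\partial$ of the pairing of $f$ with the $\mathcal S$-component of $\theta$. So (b) follows from Lemma 3.1(b).

For (c), recall that $\theta$ is $P$-equivariant. An element of $\mathrm{SL}_n(O_{(p)})$ changes $f$ by an invariant function that vanishes on totally positive frames. By (b), such a function has lift zero. ∎

### 4.2. An equivariant trivialization

From here to the end of §5 we **assume that Theorem C fails** for $\varphi$, $\ell$ and $\psi$. Let $\mathbf A'$ be the finite adeles away from $p\ell$, and let $O'$ be the semilocal ring of $O$ at $p\ell$.

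Shrink $K$ away from $\ell$, enlarging $S$, so that three conditions hold:

- $K$ is a neat product of local groups;
- $K_p$ is the principal congruence subgroup of level $p^m$;
- $\psi\circ\mathrm{sp}$ is trivial on $K$, where $\mathrm{sp}$ is the spinor norm.

By weak approximation, $Y(K)=Y_V$. Multiplying $\varphi$ by $\psi\circ\mathrm{sp}$ gives a class $\varphi_\psi\in H^1(Y_V,\varepsilon)$. The roots of its Hecke polynomial are $\psi(v)$ times those of $P_v$.

Lift $\varphi_\psi$ to a framed class $f$ with the following two properties:

- $f$ is $\mathrm{SL}_3(O_{(p)})$-invariant on totally positive frames;
- on all frames, $f$ is invariant under $x_3\mapsto x_3+O_{(p)}x_1+O_{(p)}x_2$.

This is possible because $\mathcal G$ still acts freely on pairs $(x,g)$ after these identifications. Indeed, a stabilizer either fixes a point of $\mathcal H$, and so is trivial by neatness, or fixes a three-dimensional subspace pointwise.

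Call a Schwartz function *standard at $\ell$* if its component at $\ell$ is the characteristic function of the lattice. Let $\Omega'\subset\Omega_V$ be the space of $K$-invariant functions that are standard at $\ell$.

**Proposition 4.2.** *There is an $H(\mathbf A')$-equivariant linear map $\mathfrak F:\Omega'\to\mathcal Q^+$ with*
$$\partial\mathfrak F(\Phi)=\xi(f,\Phi)\quad\text{in }H^1(\mathcal K).$$
*Its values are invariant under $P$ and under $H(O\otimes\mathbf Z_\ell)$.*

*Proof.* All levels $J$ will be hyperspecial at $\ell$.

First suppose we are given finitely many vectors $\Phi$, levels $J$ and elements $h\in H(\mathbf A')$. Choose a finite set $\Sigma\supset S$, not containing $\ell$, outside which these are all unramified. Our assumption and Propositions 2.1 and 2.2 give a Hecke operator $\tau$, supported outside $\Sigma$, with two properties. It kills $H^0(\mathrm{Sh}_J,\mathcal V)$ and $H^1(\mathrm{Sh}_J,\mathcal V)$ for all these $J$, and $\tau'\varphi_\psi=\varphi_\psi$.

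By (2), we have $\tau\xi(f,\Phi)=\partial\mathfrak F_1$ for some $\mathfrak F_1$. The element $\tau\mathfrak F_1$ does not depend on the choice of $\mathfrak F_1$. It is therefore linear in $\Phi$, independent of $J$, $P$-invariant, and equivariant for the given $h$, provided we include enough levels in our list.

Also $\tau'^2f-f$ is represented by an invariant function $f'$, which has the same two properties as $f$. Lemma 4.1 gives
$$\partial(\tau\mathfrak F_1)=\xi(\tau'^2f,\Phi)=\xi(f,\Phi)+\partial\Theta(f',\Phi).$$
So $\tau\mathfrak F_1-\Theta(f',\Phi)$ solves the problem for the given finite data.

Now write $\Omega'$ as an increasing union of finite-dimensional spaces $\Omega'_j$, fixed by levels $J_j$. By (2), the linear maps $\Omega'_j\to(\mathcal Q^+)^{J_j}$ that lift $\xi$ at level $J_j$ form a finite-dimensional affine space.

Compatibility for different $j$, invariance and equivariance are affine conditions on the product of these spaces. Each involves finitely many factors, and we have shown that any finite number of them can be met. By linear compactness they can all be met. ∎

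## 5. Nonvanishing of the lift

### 5.1. Dihedral forms with the wrong sign

Let $\mathrm{Ig}$ be the Igusa tower over the ordinary locus of $\mathrm{Sh}^{(1)}$. It is irreducible [Ri], so a section of a power of $\omega$ over it is determined by its expansion at one cusp.

Let $N\subset V$ be an indefinite plane with $L_N$ self-dual at $p\ell$, and let $K_N=K\cap\mathrm{SO}(N)(\mathbf A^p)$. We identify $\mathrm{SO}(N)$ with the norm one torus of $E=k(\sqrt{-\det N})$.

Let $t\in\mathrm{SO}(N)(k)$ lie in the identity component at $\sigma_0$. Suppose that $t\equiv1\pmod{p\ell}$ and $t^2\in K_N$. Let $\Omega_N^-$ be the space of $K_N$-invariant functions on $N\otimes\mathbf A^p$ that are standard at $\ell$ and satisfy $t\Phi=-\Phi$.

**Lemma 5.1.** *Let $\mathfrak g:\Omega_N^-\to H^0(\mathrm{Ig},\omega)$ be $\mathrm{SL}_2(\mathbf A')$-equivariant, with values fixed by $\mathrm{SL}_2(O\otimes\mathbf Z_\ell)$. Then the coefficient of $q^\alpha$ in $\mathfrak g(\Phi)$ is zero for all $\Phi$ and all $\alpha$ prime to $p$.*

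*Proof.* Suppose not. A suitable product of Katz's operators [Kz] keeps the coefficients with $\alpha$ prime to $p$ and kills the others, and it commutes with $\mathrm{SL}_2(\mathbf A^p)$. So we may assume that $\mathfrak g$ is nonzero and takes values in cusp forms.

For $w\nmid p\ell$, let $\Omega_w^{\pm}$ be the eigenspaces of $t$ on the $K_{N,w}$-invariant Schwartz functions on $N_w$. There are signs $e_w$, almost all equal to $1$ and with $\prod e_w=-1$, such that $\mathfrak g$ is nonzero on $\bigotimes_w\Omega_w^{e_w}$.

*Passage to characteristic zero.* The span of the image under the Igusa group contains an eigenvector for that group. This is a cusp form of some weight on the ordinary locus. After multiplication by a high power of the Hasse invariant, it lifts to characteristic zero.

Take an irreducible quotient of the representation that the mod $p$ form generates. We obtain a cuspidal representation $\Pi$ of $\mathrm{SL}_2$, discrete series at infinity and spherical at $\ell$, with the following property. For each $w\nmid p\ell$, the reduction of $\Pi_w$ and the space $\Omega_w^{e_w}$ have a common irreducible subquotient.

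Extend $\Pi$ to $\mathrm{GL}_2$. There is a two-dimensional $p$-adic representation $\varrho$ of $\mathrm{Gal}(\bar k/k)$ that matches the local Langlands correspondence, up to a twist, at each $w\nmid p$. If the weights are not paritious, apply [BLGGT] and [BC] to the adjoint lift, and lift the resulting projective representation by Tate's theorem.

*The local components.* Every irreducible subquotient of $\Omega_w^{e_w}$ occurs in the reduction of the Weil representation attached to a finite order character $\nu_w$ of $\mathrm{SO}(N_w)$ with $\nu_w(t)=e_w$.

If $N_w$ is anisotropic, this follows by decomposing the characteristic zero Schwartz space. If $N_w$ is split, a partial Fourier transform identifies the Schwartz space with that of $k_w^2$. This is an extension of the trivial representation by the universal principal series, and the claim follows.

That Weil representation comes from the representation of $\mathrm{GL}_2(k_w)$ with parameter $\mathrm{Ind}\,\tilde\nu_w$, where $\tilde\nu_w$ extends $\nu_w$ to $E_w^\times$. By Vignéras [Vi], two representations of $\mathrm{GL}_2(k_w)$ whose reductions share a constituent have the same semisimple parameter modulo $p$. Hence the semisimplification of $\bar\varrho$ at $w$ is a twist of that of $\mathrm{Ind}\,\tilde\nu_w$.

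*The global sign.* In particular, $\mathrm{tr}\,\bar\varrho(\mathrm{Frob}_w)=0$ for almost all $w$ inert in $E$. So $\bar\varrho^{\mathrm{ss}}=\mathrm{Ind}\,\nu$ for a $\kappa$-valued Hecke character $\nu$ of $E$.

Local twists and conjugation change the restriction of a character to $\mathrm{SO}(N_w)$ at most by inversion. So the component of $\nu$ at each $w\nmid p\ell$ takes the value $e_w$ on $t$. The remaining components are trivial on $t$:

- Above $p$, the character $\nu$ is tame and $t\equiv1$.
- Above $\ell$, the character $\nu/\nu^c$ is unramified, and $t=\lambda/\lambda^c$ for the unit $\lambda=1+t$.
- At the real places of $E$, the element $t$ is positive.

The product formula now gives $1=\nu(t)=\prod e_w=-1$, a contradiction. ∎

### 5.2. Expansion along a closed geodesic

Put $\Gamma=G(k)\cap K$. On the identity component, $\varphi$ is a homomorphism $\Gamma\to\kappa$. We choose its sign so that $f(\gamma x,1)=f(x,1)+\varphi(\gamma)$.

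Call $y\in L\otimes O'$ *admissible* if it is negative at $\sigma_0$ and $(y,y)\in O'^\times$. Let $s_y$ be the reflection in $y$.

**Proposition 5.2.** *Let $y$ be admissible and $s=s_y$. Then $\varphi(s\gamma s)=-\varphi(\gamma)$ for all $\gamma$ in some congruence subgroup.*

*Proof.* **Step 1: the geodesic.** Let $\Gamma'\subset\Gamma\cap s\Gamma s$ be a congruence subgroup whose local conditions at $p$ and $\ell$ are the principal ones of levels $p^m$ and $\ell$. For $\gamma\in\Gamma'$ write $\gamma y=y+p^m\ell u$.

By strong approximation, $\gamma\mapsto u\bmod p\ell$ is a surjective homomorphism onto $y^\perp\bmod p\ell$. In a nondegenerate ternary space over a field of odd order, more than half of the vectors are anisotropic. So the $\gamma$ for which $(u,u)\in O'^\times$ generate $\Gamma'$. It is enough to treat such a $\gamma$.

Let $N$ be the span of $y$ and $\gamma y$, and put $U=N^\perp$. Then $L=L_U\oplus L_N$ at $p\ell$, and both summands are self-dual there. Put
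$$t=s_{y+\gamma y}\,s\in\mathrm{SO}(N)(k).$$
Then $ty=\gamma y$, $t\equiv1\pmod{p^m\ell}$ and $t^2=\gamma s\gamma^{-1}s\in\Gamma$. Also $t$ lies in the identity component at $\sigma_0$. So §5.1 applies to $N$ and $t$.

Choose a basis $x_1,x_2$ of $L_U\otimes O'$, with Gram matrix $T_0$. Choose a generator $x_3$ of the vectors in $L_N\otimes O'$ orthogonal to $y$. Then $x=(x_1,x_2,x_3)$ is a totally positive frame spanning $y^\perp$.

The element $\gamma^{-1}t$ fixes $y$. Hence
$$tx=\gamma xa,\qquad a\in\mathrm{SL}_3(O'),\quad a\equiv1\ (\mathrm{mod}\ p^m),\quad a^tT(x)a=T(x).\tag{3}$$

**Step 2: a Fourier–Jacobi coefficient.** Let $R_0$ be the ring of functions on an affinoid polyannulus in the genus two space $\mathfrak T$. Products of abelian schemes give a map $\mathrm{Spec}\,R_0\times\mathrm{Sh}^{(1)}\to\mathrm{Sh}^{(3)}$.

Pull back along this map and take the coefficient of $q^{T_0}[\bar x_1,\bar x_2]$. Then map $\mathcal V_V=\mathcal V_U\otimes\mathcal V_N$ to $\mathcal M_U\otimes\mathcal V_N$ by restricting to the zero section in the first factor. At the cusps, keep only the index $[\bar x_3]$. The result is an $\mathrm{SL}_2(\mathbf A^p)$-equivariant map
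$$\mathrm{FJ}:\ \mathcal K\longrightarrow\mathrm{Cone}\big(R\Gamma(\mathrm{Sh}^{(1)},\mathcal M_U\otimes\mathcal V_N)\to\mathrm{Ind}\,R\big)[-1].$$

Let $\Phi_U$ and $\Phi_N$ be genus one Schwartz functions, standard at $\ell$, with $\Phi_N$ fixed by $K_N$. Say that $\Phi\in\Omega'$ is *adapted* to them if its restriction to the triples whose first two vectors have Gram matrix $T_0$ satisfies two conditions:

- it is supported on the $K$-orbit of $\{(x_1,x_2)\}\times V$;
- it equals $\Phi_U\otimes\Phi_N$ on $\{(x_1,x_2)\}\times V$.

Such a $\Phi$ exists, because a $K$-invariant Schwartz function on a closed $K$-stable subset extends to one on the whole space.

Put $f_N(w,g)=f((x_1,x_2,w),g)$. This is a framed class for $N$. We claim that, for adapted $\Phi$,
$$\mathrm{FJ}\,\xi(f,\Phi)=\pm\,\theta_U(\Phi_U)\cdot\xi(f_N,\Phi_N).\tag{4}$$

Over the product locus, $\mathbf A$ and $\mathcal L$ are products. Repeat §3.3 there, allowing in $\mathcal S$ the supports $Z^{(2)}\times Z^{(1)}$, where superscripts denote the genus. These contain the supports $Z^{(3)}$, and Lemma 3.1(a) holds for them by the Künneth formula.

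The upper row again has no cohomology below degree 3. The morphisms $\theta^{(3)}$ and $\theta^{(2)}\otimes\theta^{(1)}$ have the same effect on its $H^3$, so they agree. Over $R_0$, the morphism $\theta^{(2)}$ is just its $\mathcal S$-component.

By Witt's theorem and weak approximation for $\mathrm{SO}(N)$, the pairs contributing to $q^{T_0}[\bar x_1,\bar x_2]$ form a single $\mathcal G_V$-orbit, with stabilizer $\mathcal G_N$. By Lemma 3.1(b) and the choice of $\Phi$, this coefficient of $\theta^{(2)}$ is Poincaré dual to the closed geodesics $Y_N\to Y_V$. The projection formula therefore replaces the cap product over $Y_V$ by the cap product over $Y_N$ with $\theta^{(1)}(\Phi_U\otimes\Phi_N)$.

The same lowest degree argument shows that, for $\mathcal G_N$, the morphism $\theta^{(1)}$ is the product of the morphisms attached to $U$ and $N$. Finally, $f((x_1,x_2,u+w),g)$ is independent of $u\in L_U\otimes\mathbf Z_{(p)}$. This proves (4).

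**Step 3: the same coefficient of $\mathfrak F$.** Let $\mathfrak a_T(\Phi)$ be the coefficient of $q^T$ in $\mathfrak F(\Phi)(1)$, summed over the indices $[\bar x_1,\bar x_2,\bar x_3+\bar u]$ with $\bar u\in L_U/p^m$. Proposition 4.2 has two consequences.

(i) By equivariance under $\mathrm{Sym}_3$, we have $\mathfrak a_T=0$ unless $T$ is integral at $p\ell$. Also $\mathfrak a_T(\Phi)$ depends only on the restriction of $\Phi$ to the triples with Gram matrix $T$.

(ii) Suppose $a'\in\mathrm{SL}_3(O')$ preserves our set of indices. Then right multiplication by $a'$ carries $\mathfrak a_T$ to $\mathfrak a_{a'^tTa'}$.

Each $T$ that is integral at $p\ell$ and has upper block $T_0$ is obtained from some $\mathrm{diag}(T_0,\alpha)$ by adding to the third vector a unique $u\in L_U\otimes O'$. Hence, for adapted $\Phi$,
$$\mathrm{FJ}\,\mathfrak F(\Phi)(1)=\theta_U(\Phi_U)\cdot\sum_\alpha\mathfrak b_\alpha(\Phi_N)\,q^\alpha.\tag{5}$$
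Here $\mathfrak b_\alpha(\Phi_N)$ is the value of $\mathfrak a_{\mathrm{diag}(T_0,\alpha)}$ on any adapted function with $\Phi_U(0)=1$.

**Step 4: a modular form.** Right translation by $t$ is an involution of the framed classes for $N$. It acts trivially on $H^1(Y_N,\varepsilon)$, since $t$ is central in $\mathcal G_N$ and $\varepsilon(t)=1$. So $(f_N-tf_N)/2$ is represented by an invariant function $f^-$ with $f^-(w,gt)=-f^-(w,g)$.

For $\Phi_N\in\Omega_N^-$, Lemma 4.1 gives
$$\xi(f_N,\Phi_N)=\xi(f^-,\Phi_N)=\partial\Theta(f^-,\Phi_N).$$
By (4), the element
$$\mathrm{FJ}\,\mathfrak F(\Phi)\mp\theta_U(\Phi_U)\,\Theta(f^-,\Phi_N)$$
is then killed by $\partial$. So it is the $[\bar x_3]$-component of the expansion of a section of $\mathcal M_U\otimes\mathcal V_N$.

Over $\mathrm{Ig}$ this component is a section $\mathfrak f(\Phi_U,\Phi_N)$ of $\omega^2$. By (5), it does not depend on the choice of adapted $\Phi$. It is $\mathrm{SL}_2(\mathbf A')$-equivariant and spherical at $\ell$, because all its ingredients are.

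Again by (5), the meromorphic section $\mathfrak g(\Phi_N)=\mathfrak f(\Phi_U,\Phi_N)/\theta_U(\Phi_U)$ is independent of $\Phi_U$. The $\theta_U(\Phi_U)$ have no common zero, since high powers of an ample bundle are base point free. So $\mathfrak g(\Phi_N)$ is regular on $\mathrm{Ig}$, and $\mathfrak g$ satisfies the hypotheses of Lemma 5.1.

Applying that lemma with $\alpha=(x_3,x_3)$, we get
$$\mathfrak b_\alpha(\Phi_N)=\pm\big(\text{coefficient of }q^\alpha[\bar x_3]\text{ in }\Theta(f^-,\Phi_N)(1)\big).\tag{6}$$

**Step 5: evaluation.** Choose $\Phi_N\in\Omega_N^-$ whose restriction to the vectors of norm $\alpha$ is $1_{K_Nx_3}-1_{K_Ntx_3}$. An adapted $\Phi$ with $\Phi_U(0)=1$ then restricts to $1_{Kx}-1_{Ktx}$ on the triples with Gram matrix $T(x)$.

By (3), $Ktx=Kxa$. So (ii) shows that the left side of (6) is zero.

The vectors of norm $\alpha$ that are congruent to $x_3$ modulo $p^m$ form one $\mathcal G_N$-orbit. So the right side of (6) is $\pm2f^-(x_3,1)$, and hence $f^-(x_3,1)=0$.

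On the other hand, write $f(w)=f_N(w,1)$. Up to a constant, $f^-(w,1)=\frac12(f(w)-f(t^{-1}w))$, and $f^-(tx_3,1)=-f^-(x_3,1)$. By (3) we have $f(tx_3)=f(x_3)+\varphi(\gamma)$, and also $f(t^{-1}x_3)=f(tx_3)-\varphi(t^2)$. Therefore
$$-2f^-(x_3,1)=\tfrac12\big(f(tx_3)-2f(x_3)+f(t^{-1}x_3)\big)=\varphi(\gamma)-\tfrac12\varphi(t^2).$$
Since $\varphi(t^2)=\varphi(\gamma)-\varphi(s\gamma s)$, the right side is $\frac12(\varphi(\gamma)+\varphi(s\gamma s))$. It vanishes, which proves the proposition. ∎

### 5.3. Proof of Theorem C

We show that $\varphi$ is Eisenstein, which contradicts the hypothesis.

Let $\varphi_\infty$ be the image of $\varphi$ in $\varinjlim_{K'}H^1(Y(K'),\kappa)$. If $\varphi_\infty=0$, then $\varphi$ comes from $H^1(K/K',H^0(Y(K'),\kappa))$ for some $K'$, and so it is Eisenstein. Assume from now on that $\varphi_\infty\neq0$.

For $g\in G(\mathbf A_f)$, let $[\varphi_g]$ be the restriction of $g\varphi$ to the identity component. We view it in the direct limit of the groups $H^1(\Gamma',\kappa)$ over all congruence subgroups $\Gamma'$. Then $[\varphi_{\delta g}]=\delta[\varphi_g]$ for $\delta\in G(k)$. By weak approximation, $\varphi_\infty$ is determined by the function $g\mapsto[\varphi_g]$ on $G(\mathbf A')/K$.

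Theorem C fails equally for each translate $g\varphi$ with $g\in G(\mathbf A')$. So Proposition 5.2 gives $s_y[\varphi_g]=-[\varphi_g]$ for every admissible $y$.

Let $\Delta$ be the set of products $s_ys_{y'}$, with $y,y'$ admissible, that lie in $K_p\times K_\ell$. Our function is left invariant under $\Delta$, and hence under the closure of the group that $\Delta$ generates in $G(\mathbf A')$.

That closure is normalized by $G(k)\cap(K_p\times K_\ell)$. By strong approximation, it is therefore normalized by $\mathrm{Spin}(V)(k_w)$ for each $w\nmid p\ell$. A nontrivial element of $\Delta$ is noncentral in each simple factor. Taking commutators, we see that the closure contains the image of $\mathrm{Spin}(V)(k_w)$ for all $w$ outside a finite set $S'\supset S\cup\{\ell\}$.

These images are normal subgroups, so they fix $\varphi_\infty$. Thus $G(\mathbf A_f^{S'})$ acts on the span of $\varphi_\infty$ through the spinor norm.

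Let $\alpha\in k^\times$ be totally positive and close to $1$ at $S'$, and fix an admissible $y$. The Hasse principle and weak approximation for quadrics give a vector $y'$, close to $y$ at $S'$, with $(y',y')=\alpha(y,y)$. Then $\delta=s_ys_{y'}$ lies in $\Delta$, is close to $1$ at $S'$, and has spinor norm $\alpha$.

Let $\delta^{S'}$ be its component away from $S'$, and let $g$ run over a finite set of representatives for the components of $Y(K)$. For $\delta$ close enough to $1$ at $S'$,
$$[\varphi_{g\delta^{S'}}]=[\varphi_{\delta g}]=[\varphi_g].$$
So $\delta^{S'}$ fixes $\varphi_\infty$.

The action of $G(\mathbf A_f^{S'})$ on the span of $\varphi_\infty$ therefore factors through a ray class group modulo squares. Hence $\varphi$ is Eisenstein. This contradiction proves Theorem C. ∎

## 6. Galois representations

*Proof of Theorem A.* Fix $\ell\notin S$ and a character $\psi$ as in Theorem C. Let $\epsilon_p$ be the mod $p$ cyclotomic character, and put $\mathsf A=\epsilon_p\oplus1\oplus\epsilon_p^{-1}$.

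Apply Theorem C and Proposition 2.1, and twist by $\chi$. We get a semisimple orthogonal representation $\mathsf R$ of dimension 7, unramified above $\ell$. At each $v\mid\ell$ and at almost every other $v$, its Frobenius eigenvalues are $\psi(v)$ times the roots of $P_v$, together with the eigenvalues of $\mathsf A$. We must show that $\mathsf A$ is a summand of $\mathsf R$.

Let $\mathsf G$ be the finite quotient of the Galois group cut out by $\mathsf R\oplus\mathsf A$. Choose a quadratic character $\eta$ that is trivial at $\sigma_0$, unramified above $\ell$, and does not factor through $\mathsf G$. Repeating the construction with $\psi\eta$ gives a representation $\mathsf R'$.

The kernel of the surjection from the Galois group onto $\mathsf G\times\{\pm1\}$ acts unipotently in $\mathsf R'$. It acts trivially, because $\mathsf R'$ is semisimple. Decomposing under the central element $(1,-1)$, we get $\mathsf R'=\mathsf R^+\oplus(\mathsf R^-\otimes\eta)$, where $\mathsf R^\pm$ are representations of $\mathsf G$.

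By Chebotarev's theorem, the Brauer characters satisfy
$$b_{\mathsf R^+}\pm b_{\mathsf R^-}=b_{\mathsf A}\pm(b_{\mathsf R}-b_{\mathsf A})$$
for both signs. Hence $\mathsf R=\mathsf R^-\oplus\mathsf A$.

Put $r=\psi\otimes\mathsf R^-$. A semisimple self-dual representation is orthogonal exactly when its symplectic constituents have even multiplicity. Since $\mathsf R$ is orthogonal and $\mathsf A$ is a sum of characters, $r$ is orthogonal.

The representation $r$ is unramified above $\ell$, and has the required polynomials there and at almost all other places. By the Brauer–Nesbitt theorem it does not depend on $\ell$. So it has these properties at every $v\notin S$. ∎

*Proof of Theorem B.* Write $F=k(\sqrt\delta)$. Let $V=k\oplus\sqrt\delta\,B^0\subset D$ with the reduced norm, where $B^0$ is the space of elements of trace zero. After scaling the form, $V$ has the signatures required in §1.1 and has a lattice that is self-dual at $p$.

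There is an isogeny $\mathrm{SO}(V)\to\mathrm{Res}_{F/k}(D^\times/F^\times)$ with kernel $\pm1$. Translate the eigenclass so that it is nonzero on the identity component, and pull it back. The corresponding cover of that component has degree a power of $2$, so the pullback is nonzero.

Let $\alpha_u^{\pm1}$ be the normalized Satake parameters, so that $\alpha_u+\alpha_u^{-1}=a_u/\sqrt{q_u}$. The roots of $P_v$ are $\alpha_u^{\pm1}\alpha_{u'}^{\pm1}$ if $v$ splits, and $\alpha_u^{\pm1},1,-1$ if $v$ is inert.

Theorem A provides $r$, unless the pullback is Eisenstein. In that case take $r=\psi\otimes(\mathsf A\oplus\chi)$.

Since $\det r=\chi$, the Galois group of $F$ maps to $\mathrm{SO}_4(\kappa)$, and from there to $\mathrm{PGL}_2(\kappa)^2$. The two projections are exchanged by $\mathrm{Gal}(F/k)$. Let $\rho$ be one of them.

The characteristic polynomial of an element of $\mathrm{SO}_4$ determines the unordered pair of values of $\iota$ on its two projections. Apply this to $\mathrm{Frob}_v$ for split $v$, and to $\mathrm{Frob}_v^2$ for inert $v$. ∎

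## 7. Further questions

1. **Can $r$ be refined to a $\mathrm{GL}_2$-valued representation of $F$?** A version of Theorem C for similitude groups, combined with spin representations for $\mathrm{GSp}_6$, would see $a_u+a_{u'}$. It may then be possible to separate the two places by twisting.

2. **Is there a version modulo $p^m$?** A determinant valued in the Hecke algebra, with control at $p$, is what the $R=\mathbf T$ conjecture of [CV] requires.

3. **What happens without totally geodesic surfaces?** Our argument needs special points that are joined by closed geodesics. It says nothing about the Weeks manifold.
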